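\documentclass[reqno]{amsart}
\usepackage{amssymb,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\E}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bS}{\mathbb S}
\newcommand{\bP}{\mathbb P}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}

\begin{document}

\title[The largest stress in a composite]{The largest stress in a composite material with many fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the growth rate of the largest stress in a composite with many identical fibers, for conductivity and for linear elasticity, in every dimension and for every finite contrast. There is an exponent $\gamma>0$ such that, under any given uniform load, the worst arrangement of $m$ fibers produces a stress $m^{\gamma+o(1)}$. When the fibers are placed at random, the largest stress in a sample of size $L$ is almost surely $(\log L)^{\gamma+o(1)}$, and the stress in a fixed cell has tail $\exp(-t^{1/\gamma+o(1)})$. The exponent does not depend on the volume fraction of the random fibers. For the planar random checkerboard it has the value predicted by Machta and Guyer in 1987. For round fibers of small contrast it is determined, to first order, by the optimal sphere packing density.
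\end{abstract}

\maketitle

\section{Introduction and main results}

A fiber-reinforced material consists of a matrix and a very large number of inclusions of one size and shape. Damage starts where the stress is largest. The subject of this paper is how that largest value depends on the number of inclusions.

Let $d\ge2$. We treat two equations at once. In each, the strain $\E u$ takes values in a Euclidean space $\bS$, and the matrix and the fibers are described by symmetric positive definite operators $A_0$ and $A_1$ on $\bS$.
\begin{itemize}
\item \emph{Conductivity.} Here $u$ is scalar, $\bS=\bR^d$, $\E u=Du$, $A_0=I$, and $A_1=kI$ with $k>0$, $k\ne1$.
\item \emph{Elasticity.} Here $u$ is $\bR^d$-valued, $\bS$ is the space of symmetric matrices, and $\E u=(Du+Du^\top)/2$. The matrix is isotropic, $A_0\eta=\lambda_0(\tr\eta)I+2\mu_0\eta$, and $A_1-A_0$ is positive definite or negative definite.
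\end{itemize}
We also allow two shapes. For \emph{round fibers}, $F$ is the closed ball of diameter $1$ centered at $0$, and an \emph{arrangement} is a set $Z\subset\bR^d$ whose points are at mutual distances greater than $1$. The gaps may be arbitrarily small. For \emph{cubic fibers}, $F=[-1/2,1/2)^d$ and an arrangement is any $Z\subset\bZ^d$. The equation is
\begin{equation}\label{eq}
\Div(a_Z\E u)=0,\qquad a_Z=A_0+(A_1-A_0)1_{Z+F}.
\end{equation}
Write $\av fV=(\fint_V|f|^2)^{1/2}$. We measure the largest strain in a set $V$ by
\[
S(u;V)=\|\E u\|_{L^\infty(V)}\ \text{ (round fibers)},\qquad
S(u;V)=\sup_{x\in V}\av{\E u}{B_1(x)}\ \text{ (cubic fibers)}.
\]
The average removes the corner singularities of the cubes. Strain and stress are comparable, so we do not distinguish their sizes.

Babu\v ska, Andersson, Smith, and Levin \cite{basl} made a statistical and numerical study of the stress in such materials, and observed that it stays bounded when fibers approach each other. This was proved for two touching disks by Bonnetier and Vogelius \cite{bv}, for general scalar equations by Li and Vogelius \cite{lv}, and for systems by Li and Nirenberg \cite{ln}. Dong and Xu \cite{dx} weakened the assumptions to Dini conditions and improved the H\"older exponent of the gradient. Later work has dealt with higher derivatives \cite{dx2} and with the dependence on the contrast \cite{dl,lz}; see the survey \cite{dy}. The constants in the general estimates are independent of the gaps, but they are allowed to depend on the number of inclusions. These estimates therefore do not give the size of the largest stress in a sample with many fibers.

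Physicists have a prediction for this quantity. Duxbury, Beale, and Leath \cite{dbl} argued that the largest field in a random medium of size $L$ is created by the worst defect present, and so grows like a power of $\log L$. For two-component resistor networks, Machta and Guyer \cite{mg} took the worst defect to be a funnel and obtained, in the plane, the power
\begin{equation}\label{MG}
\frac12-\frac2\pi\arctan\sqrt{\min\{k,1/k\}}\,;
\end{equation}
see also \cite{cmg}. On the rigorous side, the large-scale regularity theory of stochastic homogenization \cite{as,akm,gno,go} gives an upper bound by some power of $\log L$. To our knowledge the true power has not been identified, and no lower bound of this type has been proved for these models. We identify the power and prove matching bounds.

The exponent is defined as follows. Let $\cP$ be the closure of the set of homogenized tensors of $a_Z$, where $Z$ runs over all arrangements that are $\ell\bZ^d$-periodic for some $\ell\in\mathbb N$. Let $\cH$ be the set of measurable fields $a:\bR^d\to\cP$. For $t\ge1$, let $\Theta(t)$ be the least constant such that
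\[
\av{\E u}{B_1}\le\Theta(t)\av{\E u}{B_t}
\]
whenever $a\in\cH$ and $\Div(a\E u)=0$ in $B_t$. As $\cH$ is invariant under dilations, $\Theta(t_1t_2)\le\Theta(t_1)\Theta(t_2)$. Also $1\le\Theta(t)\le t^{d/2}$. Hence we may define
\begin{equation}\label{beta}
\beta=\lim_{t\to\infty}\frac{\log\Theta(t)}{\log t},\qquad \gamma=\frac\beta d.
\end{equation}

For a \emph{load} $p\in\bS$ and a finite arrangement $Z$, let $u^Z_p$ be the solution of \eqref{eq} in $\bR^d$ with $D(u_p^Z-px)\in L^2(\bR^d)$. Our first result concerns the worst arrangement.

\begin{theorem}\label{thm1}
We have $\gamma>0$. For every $p\in\bS$ with $|p|=1$,
\[
\sup_{\#Z\le m}S(u^Z_p;\bR^d)=m^{\gamma+o(1)}\quad\text{as }m\to\infty .
\]
\end{theorem}

Next let $Z$ be random. For round fibers we use Mat\'ern's hard-core model: take a Poisson process of any intensity $\nu>0$, and keep the points that have no other point within distance $1$. For cubic fibers we use the random checkerboard: each site belongs to $Z$ independently with any probability $\nu\in(0,1)$. Fix $p\in\bS$ with $|p|=1$. Let $\Phi=px+\phi$ be the solution of \eqref{eq} in $\bR^d$ for which $D\phi$ is stationary with mean zero, so that $\phi$ is the corrector. Let $\Phi_L$ be the solution in $B_L$ with boundary values $px$, and put $Q=[0,1]^d$. The following theorem is the main result of the paper.

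\begin{theorem}\label{thm2}
Almost surely,
\begin{equation}\label{size}
\lim_{L\to\infty}\frac{\log S(\Phi;B_L)}{\log\log L}
=\lim_{L\to\infty}\frac{\log S(\Phi_{2L};B_L)}{\log\log L}=\gamma .
\end{equation}
Moreover,
\begin{equation}\label{tail}
\bP\big(S(\Phi;Q)>t\big)=\exp\big(-t^{1/\gamma+o(1)}\big)\quad\text{as }t\to\infty .
\end{equation}
\end{theorem}

The last result gives the value of $\gamma$. Let $\Delta$ be the largest packing density of the fibers. It is the sphere packing density of $\bR^d$ for round fibers, and $1$ for cubic fibers. Set $c_d=\fint_{\partial B_1}(d\omega_1^2-1)_+\,d\omega$.

\begin{theorem}\label{thm3}
For the conductivity equation the following hold.
\begin{enumerate}
\item[(i)] If $d=2$ and the fibers are squares, then $\gamma$ equals \eqref{MG} for every $k$.
\item[(ii)] In every dimension and for both shapes,
\[
\gamma=\frac{c_d\Delta}{d}\,|k-1|+O(|k-1|^2)\quad\text{as }k\to1.
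\]
\end{enumerate}
\end{theorem}

\begin{remark}
The exponent depends neither on the load nor on $\nu$. Even a very dilute composite, whose fibers are barely stiffer than the matrix, has unbounded stress, and the growth is governed by the densest packings. For disks the leading term in (ii) is $|k-1|/(4\sqrt3)$. Meyers' estimate shows that always $\gamma<1/2$. For conductivity, the De Giorgi--Nash theorem gives $\gamma<1/d$.
\end{remark}

\begin{remark}
Formula \eqref{tail} determines the stochastic integrability of the strain of the corrector: $\exp(S(\Phi;Q)^q)$ has finite expectation if $q<1/\gamma$, and infinite expectation if $q>1/\gamma$.
\end{remark}

\begin{remark}
We do not determine the factors hidden in $o(1)$, and outside Theorem \ref{thm3} the exponent is given only by \eqref{beta}. Part (i) confirms \eqref{MG} for the continuum checkerboard. We make no claim about the bond networks for which it was proposed.
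\end{remark}

The upper bounds combine the estimate of \cite{ln,dx} on the scale of one fiber with a compactness argument in the spirit of Avellaneda and Lin \cite{al} and, in the random case, with large-scale regularity. The lower bounds are the main point. They follow the rare-defect picture of \cite{dbl,mg}, but the worst defect is not known, and there are two difficulties. A singular solution need not be excited by a given uniform load. Also, a structure that is extremal over a fixed range of scales need not retain its amplification when it is repeated. We resolve the first difficulty by a Runge theorem in which the load is kept fixed and distant fibers serve as controls. For the second, we cut a cavity in a nearly extremal structure and place an extremal cluster of smaller size in it. The loss in this operation is a constant independent of the range of scales, which forces an exact power law. The same cavity argument lets us plant an extremal cluster in a random medium.

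Throughout, $N$ and $c$ denote positive constants that may change between occurrences. They may depend on $d$, $A_0$, $A_1$, and $F$, and in Section \ref{sec4} also on $\nu$ and $p$. They never depend on the arrangement. Section \ref{sec2} collects the tools. Theorems \ref{thm1}, \ref{thm2}, and \ref{thm3} are proved in Sections \ref{sec3}, \ref{sec4}, and \ref{sec5}.

\section{Preliminaries}\label{sec2}

\subsection{Notation and basic estimates}

All coefficient fields below are symmetric, with eigenvalues between the smallest and the largest eigenvalue of $A_0$ and $A_1$. An \emph{$a$-solution} is a weak solution of $\Div(a\E u)=0$. A \emph{rigid motion} is a function $\varrho$ with $\E\varrho=0$. We write $\dot H^1$ for the space of functions on $\bR^d$ with gradient in $L^2$, modulo constants. If $a-A_0$ has bounded support, the \emph{$a$-solution with load $p$} is the one with $u-px\in\dot H^1$.

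We use three standard estimates. First, by the inequalities of Caccioppoli and Korn, an $a$-solution in $B_r$ satisfies
\begin{equation}\label{cacc}
\av{\E u}{B_{r/2}}\le\frac Nr\inf_\varrho\av{u-\varrho}{B_r}\le N\av{\E u}{B_r}.
\end{equation}
Second, let $\Omega$ be a ball or $\bR^d$, let $u$ be an $a$-solution in $\Omega$, and let $a'-a$ have bounded support. There is a unique $a'$-solution $u'$ with $u'-u\in H^1_0(\Omega)$, or $u'-u\in\dot H^1$ if $\Omega=\bR^d$, and
\begin{equation}\label{pert}
\|\E(u'-u)\|_{L^2(\Omega)}\le N\|(a'-a)\E u\|_{L^2(\Omega)}.
\end{equation}
We call $u'$ the \emph{continuation} of $u$ to $a'$. Third, for round fibers, the interior gradient estimate of \cite{ln,dx} gives, for every $a_Z$-solution in $B_1(x)$,
\begin{equation}\label{LN}
\|\E u\|_{L^\infty(B_{1/2}(x))}\le N\av{\E u}{B_1(x)}.
\end{equation}
The constant is uniform because that estimate does not depend on the gaps, and $B_1(x)$ meets a bounded number of fibers. Thus, for both shapes,
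\begin{equation}\label{SS}
S(u;V)\le N\sup_{x\in V}\av{\E u}{B_1(x)},\qquad \av{\E u}{B_1(x)}\le S(u;B_1(x)).
\end{equation}

For $R\ge1$, let $\Lambda(R)$ be the least constant such that
\[
\av{\E u}{B_1(x)}\le\Lambda(R)\av{\E u}{B_R(x)}
\]
for all arrangements $Z$, all $x$, and all $a_Z$-solutions in $B_R(x)$. Clearly
\begin{equation}\label{triv}
1\le\Lambda(R)\le R^{d/2},\qquad \Lambda(tR)\le t^{d/2}\Lambda(R)\quad(t\ge1).
\end{equation}
If $\#Z\le m$, then \eqref{pert} gives $\|\E u_p^Z-p\|_{L^2}\le N|p|m^{1/2}$. Consequently
\begin{equation}\label{upper}
S(u_p^Z;\bR^d)\le N|p|\Lambda(R)\quad\text{whenever }\#Z\le NR^d .
\end{equation}

\subsection{Effective tensors}

We use the basic facts on $H$-convergence, for which see \cite[Chapters 1 and 2]{all}. It is compact, metrizable, and local. Almost everywhere convergence implies it, and changing the fields on sets whose measure tends to zero does not affect the limit. If $a_j$ $H$-converges to $a$, a weak $H^1$ limit of $a_j$-solutions is an $a$-solution, and the fluxes converge weakly. In particular, solutions with given boundary values or a given load converge weakly.

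The next lemma is a version of the locality of the $G$-closure, due to Dal Maso and Kohn and to Raitums \cite{rai}.

\begin{lemma}\label{closure}
\textup{(a)} If $r_j\to\infty$ and $a_{Z_j}(x_j+r_j\,\cdot)$ $H$-converges to $a$, then $a\in\cH$.

\textup{(b)} For every $a\in\cH$ there are arrangements $Z_r$ such that $a_{Z_r}(r\,\cdot)$ $H$-converges to $a$ as $r\to\infty$.

\textup{(c)} $\cH$ is closed under $H$-convergence.
\end{lemma}

\begin{proof}
(a) Let $y$ be a Lebesgue point of $a$. Then $a(y+h\,\cdot)\to a(y)$ in $L^1_{\rm loc}$ as $h\to0$. A diagonal argument gives a subsequence and cubes $Q_j$, with integer vertices and side tending to infinity, such that $a_{Z_j}|_{Q_j}$, rescaled to the unit cube, $H$-converges to the constant $a(y)$. Delete the fibers within distance $1$ of $\partial Q_j$. This does not change the limit, and what remains in $Q_j$ extends to a periodic arrangement. The solutions of the cell problems and their mean fluxes converge. So the homogenized tensors tend to $a(y)$, and $a(y)\in\cP$.

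(b) Suppose first that, on each cube of a grid, $a$ is the homogenized tensor of a periodic arrangement. Fill each dilated cube with the corresponding arrangement, and delete the fibers near its faces. Periodic homogenization and locality give the claim. Every $a\in\cH$ is an almost everywhere limit of such fields, and a diagonal argument finishes the proof.

Part (c) follows from (b), a diagonal argument, and (a).
\end{proof}

The homogenized tensor $P$ of a periodic arrangement with volume fraction $\theta$ obeys the Voigt--Reuss bounds
\begin{equation}\label{VR}
\big((1-\theta)A_0^{-1}+\theta A_1^{-1}\big)^{-1}\le P\le(1-\theta)A_0+\theta A_1.
\end{equation}
Apply them to $Z=\ell\bZ^d$ with $\ell\to\infty$. Passing to a subsequence, we obtain $P_i\in\cP$ and $\theta_i\downarrow0$ with
\begin{equation}\label{dilute}
(P_i-A_0)/\theta_i\to M_0,\qquad M_0\text{ positive or negative definite}.
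\end{equation}
Indeed, $M_0$ lies between $A_0(A_0^{-1}-A_1^{-1})A_0$ and $A_1-A_0$, which are definite of the same sign. In particular $A_0\in\cP$.

For $|\xi|=1$ define the symmetric operator $\Gamma(\xi)$ on $\bS$ by
\[
\Gamma(\xi)\eta\cdot\zeta=(\eta\cdot\xi)(\zeta\cdot\xi),\qquad\text{or}\qquad
\Gamma(\xi)\eta\cdot\zeta=\mu_0^{-1}\big(\eta\xi\cdot\zeta\xi-\kappa_0(\eta\xi\cdot\xi)(\zeta\xi\cdot\xi)\big),
\]
for conductivity and elasticity respectively. Here $\kappa_0=(\lambda_0+\mu_0)/(\lambda_0+2\mu_0)\in(0,1)$. If $w\in\dot H^1$ and $\Div(A_0\E w+f)=0$ with $f\in L^2(\bR^d;\bS)$, then $\widehat{\E w}(\xi)=-\Gamma(\xi/|\xi|)\hat f(\xi)$.

Let $\mathcal T$ be the set of all limits $\lim_{n}(P^n-A_0)/t_n$ with $P^n\in\cP$ and $t_n\downarrow0$.

\begin{lemma}\label{algebra}
If $\eta,\zeta\in\bS$ and $M\eta\cdot\zeta=0$ for all $M\in\mathcal T$, then $\eta=0$ or $\zeta=0$.
\end{lemma}

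\begin{proof}
Laminate $P_i$ and $A_0$ in proportions $t$ and $1-t$, with normal $\xi$. By the lamination formula \cite{fm} and Lemma \ref{closure}(c),
\[
A_0+t\big((P_i-A_0)^{-1}+(1-t)\Gamma(\xi)\big)^{-1}\in\cP
\]
for large $i$. Letting $t\to0$, we see that $\mathcal T$ contains
\[
\big((P_i-A_0)^{-1}+\Gamma(\xi)\big)^{-1}=(P_i-A_0)-\theta_i^2M_0\Gamma(\xi)M_0+o(\theta_i^2).
\]
Put $\eta'=M_0\eta$ and $\zeta'=M_0\zeta$. Subtract the relations for two values of $\xi$, divide by $\theta_i^2$, and let $i\to\infty$. We find that $\Gamma(\xi)\eta'\cdot\zeta'$ is independent of $\xi$. Since $M_0\in\mathcal T$, we also have $\eta'\cdot M_0^{-1}\zeta'=0$.

For conductivity, a choice $\xi\perp\eta'$ shows that the constant is zero. Hence $\eta'=0$ or $\zeta'=0$. For elasticity we have, for some constant $b$, the polynomial identity
\[
|\xi|^2(\eta'\xi\cdot\zeta'\xi)-\kappa_0(\eta'\xi\cdot\xi)(\zeta'\xi\cdot\xi)=b|\xi|^4 .
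\]
As $|\xi|^2$ is irreducible over $\bR$, it divides one of the two quadratic forms in the product. Say $\eta'=b_1I$. If $b_1\neq0$, the identity shows that $b_1(1-\kappa_0)\zeta'\xi\cdot\xi$ is constant on the unit sphere, so $\zeta'=b_2I$. Then $b_1b_2\,I\cdot M_0^{-1}I=0$, and $b_2=0$ because $M_0$ is definite.
\end{proof}

\subsection{Cavities}

We first observe that a cavity cannot screen a field completely.

\begin{lemma}\label{cavity}
Let $u$ be an $a$-solution in $\bR^d$ with $\E u\not\equiv0$ in a ball $B$. Let $a'=A_0$ in $B$ and $a'=a$ elsewhere. Then the continuation $u'$ of $u$ to $a'$ has $\E u'\not\equiv0$ in $B$.
\end{lemma}

\begin{proof}
Otherwise $a\E u'=a'\E u'$ everywhere. Then $u'-u\in\dot H^1$ is an $a$-solution, and so $\E u=\E u'$. This contradicts the assumption on $u$.
\end{proof}

Next we show that a cluster placed in a large cavity responds as it would in free space.

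\begin{lemma}\label{insert}
Let $s\ge10$, $R\ge1$, and $q\in\bS$. Let $\Omega\supset B_{sR}$ be a ball or $\bR^d$. Let $v$ be an $a$-solution in $\Omega$, where
\[
a=A_0\quad\text{and}\quad|\E v-q|\le|q|/s\quad\text{in }B_{sR}.
\]
Let $Z$ be an arrangement whose fibers lie in $B_{2R}$, and let $\tilde v$ be the continuation of $v$ to the field obtained by adding these fibers to $a$. Then
\[
\av{\E(\tilde v-u_q^Z)}{B_1(x)}\le N_0s^{-1}|q|\Lambda(R)\quad\text{for all }x\in B_R,
\]
where $N_0$ is independent of $s$, $R$, and $\Omega$.
\end{lemma}

\begin{proof}
By \eqref{pert}, the $L^2$ norms of $\E(\tilde v-v)$ and of $\E u^Z_q-q$ are at most $N|q|R^{d/2}$. So $w=\tilde v-u_q^Z$ is an $a_Z$-solution in $B_{sR}$ with $\av{\E w}{B_{sR}}\le N|q|/s$. Let $h$ be the $A_0$-solution in $B_{sR}$ with the boundary values of $w$. By \eqref{pert} and interior estimates, $|\E h|\le N|q|/s$ in $B_{2R}$. Since $w$ is the continuation of $h$ to $a_Z$, \eqref{pert} now gives $\av{\E w}{B_{2R}}\le N|q|/s$. Apply the definition of $\Lambda(R)$ in $B_R(x)$.
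\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{sec3}

The theorem will follow from two propositions.

\begin{prop}\label{excite}
There is $N_1$ with the following property. For every $R\ge1$ and $q\in\bS$ there are an arrangement $Z$ with all fibers in $B_R$ and a point $x\in B_R$ such that
\[
\av{\E u_q^Z}{B_1(x)}\ge|q|\Lambda(R)/N_1 .
\]
\end{prop}

\begin{prop}\label{power}
We have $\beta>0$, and $\Lambda(R)=R^{\beta+o(1)}$ as $R\to\infty$.
\end{prop}

\subsection{Excitation by a fixed load}

The proof of the next lemma starts from the duality argument of Lax and Malgrange for Runge approximation. It uses no unique continuation for $a$.

\begin{lemma}\label{runge}
Let $a\in\cH$ and $0\ne p\in\bS$. For $P\in\cP$ and a ball $U$ whose closure is disjoint from $\overline B_{1/2}$, let $u^{U,P}$ be the solution with load $p$ for the field equal to $a$ in $B_{1/2}$, to $P$ in $U$, and to $A_0$ elsewhere. Then every $a$-solution $v$ in $B_1$ lies in the $L^2(B_{1/4})$-closure of the span of the functions $u^{U,P}$ and the rigid motions.
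\end{lemma}

\begin{proof}
Let $g\in L^2(B_{1/4})$ be orthogonal to this span. We must show that $\int g\cdot v=0$. Let $a^0$ and $u^0$ be the field and the solution for $P=A_0$. As $g$ is orthogonal to constants, there is $G\in\dot H^1$ with
\begin{equation}\label{dual}
\int a^0\E G\cdot\E\varphi=\int g\cdot\varphi\quad\text{for all }\varphi\in\dot H^1 .
\end{equation}
Take $\varphi=u^{U,P}-u^0$, and test the equation for this difference with $G$. This gives
\[
\int_U(P-A_0)\E u^{U,P}\cdot\E G=0.
\]
By \eqref{pert}, $\E u^{U,P}\to\E u^0$ in $L^2(U)$ as $P\to A_0$. Hence $\int_UM\E u^0\cdot\E G=0$ for every $M\in\mathcal T$. Since $U$ is arbitrary, $M\E u^0\cdot\E G=0$ at every point outside $\overline B_{1/2}$.

Now $\E u^0\to p\ne0$ at infinity, by interior estimates for $A_0$. So Lemma \ref{algebra} shows that $\E G=0$ for large $|x|$. By analyticity, $G$ equals a rigid motion $\varrho$ outside $\overline B_{1/2}$, and $G-\varrho\in H_0^1(B_{1/2})$. Use \eqref{dual} with $\varphi=\chi v$, where $\chi\in C_c^\infty(B_1)$ equals $1$ near $\overline B_{1/2}$:
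\[
\int g\cdot v=\int_{B_{1/2}}a\E(G-\varrho)\cdot\E v=0.\qedhere
\]
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{excite}]
For $|p|=1$, let $K_p(R)$ be the supremum of $\av{\E u_p^Z}{B_1(x)}$ over all $x\in B_R$ and all arrangements with fibers in $B_R$. It is finite, nondecreasing in $R$, and at least $1$. It suffices to prove $\Lambda(R)\le NK_p(R)$. We claim that there is an integer $j\ge8$ such that
\begin{equation}\label{claim}
\Lambda(R)\le jK_p(jR)+\tfrac12\Lambda(R/8)\quad\text{for all }R\ge j\text{ and }|p|=1.
\end{equation}
Granting this, iteration and \eqref{triv} give $\Lambda(R)\le2jK_p(jR)+j^{d/2}\le NK_p(jR)$ for all $R\ge1$. Hence $\Lambda(R)\le j^{d/2}\Lambda(R/j)\le NK_p(R)$ for $R\ge j$. The range $R\le j$ is trivial.

Suppose that \eqref{claim} fails for every $j$. Then there are $R_j\ge j$, unit loads $p_j$, arrangements $Z_j$, and $a_{Z_j}$-solutions $u_j$ in $B_{R_j}(x_j)$ such that $\av{\E u_j}{B_{R_j}(x_j)}=1$ and
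\begin{equation}\label{fail}
\av{\E u_j}{B_1(x_j)}>jK_{p_j}(jR_j)+\tfrac12\Lambda(R_j/8).
\end{equation}
After an integer translation, $x_j\in Q$. Pass to a subsequence and subtract rigid motions. We may then assume that $p_j\to p$, that $a_{Z_j}(x_j+R_j\,\cdot)$ $H$-converges to some $a\in\cH$, and that $R_j^{-1}u_j(x_j+R_j\,\cdot)$ converges weakly in $H^1(B_1)$ to an $a$-solution $v$.

Fix $\varepsilon>0$. Lemma \ref{runge} gives finitely many numbers $b_n$ and pairs $(U_n,P^n)$, and a rigid motion $\varrho$, with
\[
\Big\langle v-\varrho-\sum_nb_nu^{U_n,P^n}\Big\rangle_{B_{1/4}}<\varepsilon .
\]
Let $Z_j^n$ consist of the fibers of $Z_j$ contained in $B_{R_j/2}(x_j)$, together with fibers in $x_j+R_jU_n$ that realize $P^n$ as in Lemma \ref{closure}(b). Put $u_j^n=u_{p_j}^{Z_j^n}$. After the same rescaling and the addition of constants, $u_j^n$ converges to $u^{U_n,P^n}$ in $L^2_{\rm loc}$. For large $j$, the function $w_j=u_j-\sum_nb_nu_j^n$ is an $a_{Z_j}$-solution in $B_{R_j/4}(x_j)$. By \eqref{cacc},
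\[
\av{\E w_j}{B_{R_j/8}(x_j)}\le N\varepsilon\le\tfrac12
\]
for large $j$, if $\varepsilon$ was chosen small enough. Also, all fibers of $Z_j^n$ lie in $B_{jR_j}$ for large $j$. Therefore
\[
\av{\E u_j}{B_1(x_j)}\le\sum_n|b_n|\,K_{p_j}(jR_j)+\tfrac12\Lambda(R_j/8).
\]
This contradicts \eqref{fail} once $j>\sum_n|b_n|$.
\end{proof}

From now on we fix
\begin{equation}\label{s}
s=\max\{10,\,4N_0N_1\}.
\end{equation}

\subsection{The power law}

\begin{lemma}\label{unbounded}
The function $\Theta$ is unbounded.
\end{lemma}

\begin{proof}
Let $U\subset B_1$ be a ball with $0\notin\overline U$, and let $P_i$ be as in \eqref{dilute}. Define a linear map $T$ on $\bS$ by $Tp=\E u(0)$, where $u$ is the solution with load $p$ for the field $A_0+(P_i-A_0)1_U$. Let $\mathcal G$ be the kernel of the Fourier multiplier $\Gamma(\xi/|\xi|)$. Then
\[
T=I+\theta_iWM_0+o(\theta_i),\qquad W=-\int_U\mathcal G(y)\,dy .
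\]
Away from $0$, the kernel $\mathcal G$ is smooth, even, symmetric, and homogeneous of degree $-d$, and it has mean zero on spheres. It does not vanish identically there, because $\Gamma$ is not constant. So, for some $\eta\in\bS$, the function $\mathcal G(y)\eta\cdot\eta$ takes both signs. We can thus choose $U$ so that $W\eta\cdot\eta$ has the sign of $M_0$. Then $WM_0$ has a positive eigenvalue. Fix $i$ so large that $T$ has an eigenvalue of modulus greater than $1$.

Suppose that $a\in\cH$ equals $A_0$ near $0$ and outside $B_1$, and that its solution $u$ with load $p$ has $\E u(0)=q$. Replace $a$ by $P_i$ in $\rho U$, and let $u_\rho$ be the new solution. By \eqref{pert}, the functions $\rho^{-1}(u_\rho-u)(\rho\,\cdot)$ are bounded in $\dot H^1$. As $\rho\to0$, they converge weakly to $u^*-qx$, where $u^*$ is the solution with load $q$ for $A_0+(P_i-A_0)1_U$. Hence $\E u_\rho(0)\to Tq$.

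Repeating this $n$ times, we obtain a field in $\cH$, equal to $A_0$ near $0$ and outside $B_1$, for which $\E u(0)$ is as close to $T^np$ as we wish. On the other hand, $\av{\E u}{B_1}\le N|p|$ by \eqref{pert}. Since $\|T^n\|\to\infty$, the lemma follows.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{power}]
\emph{Step 1: the upper bound.} There is $N_2$ such that, for each $t\ge4$ and all $r\ge r_0(t)$, every $a_Z$-solution in $B_{tr}(x)$ satisfies
\begin{equation}\label{onestep}
\av{\E u}{B_r(x)}\le N_2\Theta(t/2)\av{\E u}{B_{tr}(x)}.
\end{equation}
To see this, take any sequence of solutions with $r_j\to\infty$. Rescale it to $B_t$, normalize by $\av{\E u_j}{B_t}=1$, and subtract rigid motions. By Lemma \ref{closure}(a), a subsequence converges in $L^2(B_2)$ to an $a$-solution $u$ with $a\in\cH$, and $\av{\E u}{B_2}\le\Theta(t/2)$. Both inequalities in \eqref{cacc} then give $\limsup\av{\E u_j}{B_1}\le N\Theta(t/2)$ along the subsequence. So \eqref{onestep} holds with $N_2=2N$. Iterating \eqref{onestep} and then letting $t\to\infty$, we get
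\[
\limsup_{R\to\infty}\frac{\log\Lambda(R)}{\log R}\le\beta .
\]

\emph{Step 2: a cavity in a nearly extremal structure.} By Lemma \ref{unbounded}, there are $t_j\to\infty$ with $\Theta(t_j)\to\infty$. Choose $a_j\in\cH$ and $a_j$-solutions $u_j$ in $B_{t_j}$ with
\[
\av{\E u_j}{B_1}=1,\qquad \av{\E u_j}{B_{t_j}}\le2/\Theta(t_j).
\]
The class $\cH$ is invariant under translations and dilations. Thus, for $|y|\le t_j/2$,
\[
\av{\E u_j}{B_{1/2}(y)}\le\Theta(t_j)\av{\E u_j}{B_{t_j/2}(y)}\le2^{1+d/2}.
\]
After subtracting rigid motions and passing to a subsequence, $a_j$ $H$-converges to some $a$, and $u_j$ converges weakly in $H^1_{\rm loc}(\bR^d)$ to an $a$-solution $u$. By \eqref{cacc}, $\E u\not\equiv0$ in $B_2$.

Replace $a_j$ and $a$ by $A_0$ in $B_2$. Call the new fields $a_j'$ and $a'$. Let $u_j'$ and $u'$ be the continuations of $u_j$ in $B_{t_j}$ and of $u$ in $\bR^d$. By \eqref{pert}, the differences $u'_j-u_j$, extended by zero, are bounded in $\dot H^1$. So they converge weakly to $u'-u$, and $\E u_j'\to\E u'$ locally uniformly in $B_2$. Lemma \ref{cavity} gives $x_0\in B_2$ with $q:=\E u'(x_0)\ne0$. Choose $\rho>0$ with $\overline{B_{2\rho}(x_0)}\subset B_2$ such that, for all large $j$,
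\begin{equation}\label{nearq}
|\E u_j'-q|\le|q|/(2s)\quad\text{in }B_{2\rho}(x_0).
\end{equation}
It is essential that $q$ and $\rho$ do not depend on $j$.

\emph{Step 3: insertion of a cluster.} Fix a large $j$. For large $R$ put $r=sR/\rho$. By Lemma \ref{closure}(b) there are arrangements $Z_r$, with no fiber meeting $B_{2r}$, such that $a_{Z_r}(r\,\cdot)$ $H$-converges to $a'_j$. Let $v$ be the $a_{Z_r}$-solution in $B_{rt_j}$ with boundary values $ru_j(\cdot/r)$. Let $z\in\bZ^d$ be a point nearest to $rx_0$. As $R\to\infty$, the strain $\E v(r\,\cdot)$ converges to $\E u'_j$ locally uniformly in $B_2$. By \eqref{nearq}, for $R\ge R_0(j)$,
\[
|\E v-q|\le|q|/s\quad\text{in }B_{sR}(z).
\]

Take $Z$ and $x$ from Proposition \ref{excite} for this $R$ and $q$. Then $Z_r\cup(z+Z)$ is an arrangement. Let $\tilde v$ be the continuation of $v$ to it. By Lemma \ref{insert} and \eqref{s},
\[
\av{\E\tilde v}{B_1(z+x)}\ge|q|\Lambda(R)/(2N_1).
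\]
Since $\tilde v$ has the boundary values $ru_j(\cdot/r)$, the energy estimate gives
\[
\av{\E\tilde v}{B_{rt_j}}\le N\av{\E u_j}{B_{t_j}}\le N/\Theta(t_j).
\]
The ball $B_{rt_j/2}(z+x)$ lies in $B_{rt_j}$. With $T_j=st_j/(2\rho)$, we conclude that
\begin{equation}\label{super}
\Lambda(T_jR)\ge c_*\Theta(t_j)\Lambda(R)\quad\text{for all }R\ge R_0(j),
\end{equation}
where $c_*>0$ is independent of $j$ and $R$.

Every large number has the form $T_j^nR$ with $R\in[R_0(j),T_jR_0(j)]$. So \eqref{super} implies
\[
\liminf_{R\to\infty}\frac{\log\Lambda(R)}{\log R}\ge\frac{\log(c_*\Theta(t_j))}{\log T_j}.
\]
The right-hand side is positive for large $j$, and it tends to $\beta$ as $j\to\infty$. Together with Step 1, this proves both assertions.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm1}]
By \eqref{upper}, the supremum in the theorem is at most $N\Lambda(m^{1/d})$. A ball of radius $cm^{1/d}$ contains at most $m$ fibers. So, by Proposition \ref{excite} and \eqref{SS}, the supremum is at least $\Lambda(cm^{1/d})/N_1$ for large $m$. Now apply Proposition \ref{power}.
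\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{sec4}

Both random fields are $\bZ^d$-stationary and have a finite range of dependence. In the elastic case, add to the energy density a small positive multiple of the null Lagrangian $(\tr Du)^2-\tr((Du)^2)$. This leaves the equation unchanged and makes the coefficients strongly elliptic. We may therefore use the following known result. See \cite{as} and \cite[Chapters 1--3]{akm}, and \cite{gno,go} for the setting of systems.

\begin{prop}\label{akm}
Let $0<\tau<d$. There are $\alpha>0$, $N_\tau$, and a random variable $\cX\ge1$, with $\bP(\cX>r)\le2\exp(-r^\tau/N_\tau)$, such that the following hold whenever $\cX\le r\le R$.
\begin{enumerate}
\item[(i)] Every $a_Z$-solution in $B_R$ satisfies $\av{Du}{B_r}\le N_\tau\av{Du}{B_R}$.
\item[(ii)] $\inf_b\av{\Phi-px-b}{B_R}+\av{\Phi_R-px}{B_R}\le N_\tau R^{1-\alpha}$, the infimum being over constants.
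\end{enumerate}
Moreover, almost surely, $a_Z(R\,\cdot)$ $H$-converges to a deterministic constant $\bar A$ as $R\to\infty$.
\end{prop}

Let $\cX(z)$ be the corresponding variable for balls centered at $z\in\bZ^d$. By (i) and Caccioppoli's inequality, almost surely $\Phi$ is, up to constants, the only entire solution with $\inf_b\av{\Phi-px-b}{B_R}=o(R)$.

\subsection{The tail}

By (ii) and Caccioppoli's inequality, $\av{\E\Phi}{B_r}\le N$ for $r\ge\cX$. So \eqref{SS} and Proposition \ref{power} give
\[
S(\Phi;Q)\le N\Lambda(\cX+d)\le N_\varepsilon\cX^{\beta+\varepsilon}
\]
for every $\varepsilon>0$. Letting $\tau\uparrow d$ and $\varepsilon\downarrow0$, we obtain
\begin{equation}\label{uptail}
\bP\big(S(\Phi;Q)>t\big)\le\exp\big(-t^{1/\gamma-o(1)}\big).
\end{equation}
The reverse inequality follows from the next lemma, with $R=t^{\varepsilon+1/\beta}$, and Proposition \ref{power}.

\begin{lemma}\label{plant}
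For all large $R$,
\[
\bP\big(S(\Phi;Q)\ge c\Lambda(R)\big)\ge\exp(-NR^d\log R).
\]
\end{lemma}

\begin{proof}
Let $\Pi$ be the underlying Poisson or Bernoulli point process.

\emph{Step 1: emptying a ball.} Let $\Pi^0=\Pi\setminus B_H$, and let $a^0$ be the field that it generates. Then $a^0=A_0$ in $B_{H-d}$, and $a^0=a_Z$ outside $B_{H+d}$. Let $\Phi^0$ be the continuation of $\Phi$ to $a^0$. As $H\to\infty$, almost surely $a^0(H\,\cdot)$ $H$-converges to the field $a'$ equal to $A_0$ in $B_1$ and to $\bar A$ elsewhere. By Proposition \ref{akm}(ii) and \eqref{pert}, the functions $H^{-1}\Phi^0(H\,\cdot)$ converge weakly in $H^1_{\rm loc}$, modulo constants, to the continuation $u'$ of the $\bar A$-solution $px$ to $a'$.

The function $u'$ is deterministic. By Lemma \ref{cavity}, $q:=\E u'(x_0)\neq0$ for some $x_0\in B_1$. Choose $\rho>0$ such that $\overline{B_{2\rho}(x_0)}\subset B_1$ and $|\E u'-q|\le|q|/(2s)$ in $B_{2\rho}(x_0)$. Put $H=sR/\rho$, and let $z\in\bZ^d$ be a point nearest to $Hx_0$. For large $R$, the event
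\[
E_0=\big\{|\E\Phi^0-q|\le|q|/s\ \text{ in }B_{sR}(z)\big\}
\]
has probability at least $1/2$.

\emph{Step 2: prescribing the points in the ball.} Take $Z^*$ and $x$ from Proposition \ref{excite} for this $R$ and $q$. For cubic fibers, let $E_1$ be the event $\Pi\cap B_H=z+Z^*$. Then $\bP(E_1)\ge\exp(-NR^d)$.

For round fibers, put $h=R^{-d-2}$. Let $E_1$ be the event that $\Pi$ has exactly one point in each ball $B_h(z+(1+3h)y)$, $y\in Z^*$, and no other point in $B_H$. Then
\[
\bP(E_1)=e^{-\nu|B_H|}(\nu|B_h|)^{\#Z^*}\ge\exp(-NR^d\log R).
\]
On $E_1$ these points are at mutual distances greater than $1$, and they are far from $\partial B_H$. So all of them are kept. They form an arrangement $z+Z'$, where each point of $Z'$ is within $4hR$ of the corresponding point of $Z^*$. By \eqref{pert} and the pointwise bound \eqref{upper},
\[
\|\E(u_q^{Z'}-u_q^{Z^*})\|_{L^2}\le N|q|\Lambda(R)(R^d\,hR)^{1/2}=N|q|\Lambda(R)R^{-1/2}.
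\]
For cubic fibers put $Z'=Z^*$. In both cases, for large $R$, the fibers of $Z'$ lie in $B_{2R}$ and
\begin{equation}\label{robust}
\av{\E u_q^{Z'}}{B_1(x)}\ge|q|\Lambda(R)/(2N_1).
\end{equation}

\emph{Step 3: resampling.} Let $\Pi^1$ be independent of $\Pi$, with the law of $\Pi\cap B_H$ conditioned on $E_1$. Then $\Pi^0\cup\Pi^1$ has the law of $\Pi$ conditioned on $E_1$. Let $\tilde\Phi$ be the continuation of $\Phi^0$ to the field generated by $\Pi^0\cup\Pi^1$. As $\tilde\Phi-\Phi\in\dot H^1$, we have $\inf_b\av{\tilde\Phi-px-b}{B_r}=o(r)$. By the uniqueness noted above, $\tilde\Phi$ is almost surely the solution $\Phi$ associated with $\Pi^0\cup\Pi^1$.

On $E_0$, Lemma \ref{insert}, \eqref{s}, and \eqref{robust} give $\av{\E\tilde\Phi}{B_1(z+x)}\ge|q|\Lambda(R)/(4N_1)$. Hence
\[
\bP\big(\av{\E\Phi}{B_1(z+x)}\ge c\Lambda(R)\big)\ge\tfrac12\bP(E_1).
\]
The ball $B_1(z+x)$ is covered by $3^d$ integer translates of $Q$. The lemma now follows from \eqref{SS} and stationarity.
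\end{proof}

This proves \eqref{tail}.

\subsection{The largest stress}

It suffices to treat integer $L$ for $\Phi$. By \eqref{uptail} and stationarity, for each $\varepsilon>0$ the probability that $S(\Phi;B_L)>(\log L)^{\gamma+\varepsilon}$ decays faster than any power of $L$. The Borel--Cantelli lemma gives the upper bound for $\Phi$ in \eqref{size}.

For the lower bound we localize. Use Proposition \ref{akm} with $\tau=1$, and put $r=(\log L)^2$ and $\ell=\sqrt L$. For $z\in\bZ^d$, let $\Phi^z$ be the solution in $B_\ell(z)$ with boundary values $px$. If $\cX(z)\le r$, then (ii), Caccioppoli's inequality, and (i) give
\[
\av{D(\Phi-\Phi^z)}{B_r(z)}\le N\av{D(\Phi-\Phi^z)}{B_{\ell/2}(z)}\le N\ell^{-\alpha}.
\]
Therefore, for large $L$,
\begin{equation}\label{local}
S(\Phi-\Phi^z;z+Q)\le Nr^{d/2}\ell^{-\alpha}\le1\quad\text{if }\cX(z)\le r .
\end{equation}
The probability of $\cX(z)>r$ decays faster than any power of $L$. So, almost surely, for all large $L$,
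\begin{equation}\label{allgood}
\cX(z)\le(\log L)^2\quad\text{for every }z\in\bZ^d\cap B_{2L}.
\end{equation}

Let $0<\varepsilon<\gamma$ and $t=(\log L)^{\gamma-\varepsilon}$. By \eqref{tail}, $\bP(S(\Phi;Q)>t+2)\ge2L^{-1/4}$ for large $L$. By \eqref{local}, each event $\{S(\Phi^z;z+Q)>t+1\}$ has probability at least $L^{-1/4}$. This event depends only on $\Pi\cap B_{\ell+d}(z)$. There are at least $cL^{d/2}\ge cL$ lattice points in $B_{L/2}$ at mutual distances at least $3\ell$, and the corresponding events are independent. The probability that none of them occurs is at most $\exp(-cL^{3/4})$. By the Borel--Cantelli lemma, \eqref{local}, and \eqref{allgood}, almost surely $S(\Phi;B_L)>t$ for all large $L$. This proves \eqref{size} for $\Phi$.

Finally, let $L$ be any large real number. By (ii) and Caccioppoli's inequality,
\[
\av{D(\Phi-\Phi_{2L})}{B_{3L/2}}\le NL^{-\alpha}.
\]
Apply (i) in $B_{L/4}(z)$ for each $z\in\bZ^d\cap B_{L+d}$, and use \eqref{allgood}. As in \eqref{local}, we get $S(\Phi-\Phi_{2L};B_L)\to0$ almost surely. The assertion for $\Phi_{2L}$ follows, and the proof of Theorem \ref{thm2} is complete. \qed

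\section{Proof of Theorem \ref{thm3}}\label{sec5}

We shall use the following observation. Let $\sigma$ be a scalar function on $\partial B_1$ with $\sigma I\in\cP$ everywhere. Let $f$ be an eigenfunction of
\begin{equation}\label{eig}
-\Div_{\partial B_1}(\sigma\nabla f)=\mu\sigma f,\qquad \mu=\lambda(\lambda+d-2),\quad\lambda>0.
\end{equation}
Then $|x|^\lambda f(x/|x|)$ is a solution for the field $\sigma(x/|x|)I\in\cH$. Hence $\Theta(t)\ge t^{1-\lambda}$, and $\beta\ge1-\lambda$.

\subsection{The planar checkerboard}

Put $\kappa=\min\{k,1/k\}$ and $\lambda=\frac4\pi\arctan\sqrt\kappa$. For square fibers, both $I$ and $kI$ belong to $\cP$. Let $\sigma$ alternate between $1$ and $k$ on the four quadrants. Measure the angle $\psi$ from the bisector of a quadrant of higher conductivity. Take $f=\cos\lambda\psi$ for $|\psi|\le\pi/4$, and a multiple of $\sin\lambda(\pi/2-\psi)$ for $\pi/4\le\psi\le3\pi/4$. Extend by $f(\psi+\pi)=-f(\psi)$. The transmission conditions reduce to $\tan^2(\lambda\pi/4)=\kappa$, which holds. This is Kellogg's solution \cite{kel}, and it shows that $\beta\ge1-\lambda$.

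Conversely, Piccinini and Spagnolo \cite{ps} proved the following for planar solutions with a measurable scalar coefficient $a$ satisfying $\inf a/\sup a\ge\kappa$: the quantity $r^{-2\lambda}\int_{B_r}a|Du|^2$ is nondecreasing in $r$. Thus $\Lambda(R)\le NR^{1-\lambda}$, and Proposition \ref{power} gives $\beta\le1-\lambda$. So $\gamma=(1-\lambda)/2$, which is \eqref{MG}.

\subsection{Small contrast}

Let $\delta=|k-1|$ be small. In this subsection the constants depend only on $d$. By \eqref{VR}, each $P\in\cP$ satisfies
\begin{equation}\label{first}
|P-I-(k-1)\theta I|\le N\delta^2\quad\text{for some }\theta\in[0,\Delta].
\end{equation}

\emph{Lower bound.} There are periodic arrangements that are invariant under the symmetries of the cube and have volume fraction arbitrarily close to $\Delta$. For round fibers, fill a fundamental simplex of a large cube with a nearly optimal packing and reflect it. The homogenized tensors of such arrangements are scalar. So $\cP$ contains $\bar\sigma I$ with $\bar\sigma=1+(k-1)\Delta+O(\delta^2)$.

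Let $\sigma(\omega)=\bar\sigma$ where $(k-1)(d\omega_1^2-1)>0$, and $\sigma(\omega)=1$ elsewhere. As $\sigma$ is even, $\omega_1$ is an admissible test function for the first positive eigenvalue in \eqref{eig}. Since $d\omega_1^2-1$ has mean zero,
\[
\mu\le\frac{\fint\sigma(1-\omega_1^2)}{\fint\sigma\omega_1^2}
=d-1-\frac{|\bar\sigma-1|c_d}{\fint\sigma\omega_1^2}
=d-1-dc_d\Delta\delta+O(\delta^2).
\]
Hence $\beta\ge1-\lambda\ge c_d\Delta\delta-N\delta^2$.

\emph{Upper bound.} We derive a differential inequality for the mean gradient, in the spirit of Maz'ya and McOwen \cite{mm}. Let $a\in\cH$, and let $u$ be an $a$-solution in $B_1$ with $\av{Du}{B_1}=1$. Put $f=(a-I)Du$ and
\[
g(r)=\fint_{B_r}Du,\qquad J(r)=\fint_{B_r}(Du+f),\qquad q(r)=g(r)+\frac{J(r)-g(r)}d.
\]
The divergence theorem gives $g=\frac dr\fint_{\partial B_r}u\,\omega$, where $\omega=x/|x|$. Since $Du+f$ is divergence free, it also gives $J=d\fint_{\partial B_r}((Du+f)\cdot\omega)\,\omega$. Therefore, for almost every $r$,
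\[
rg'=J-g-d\fint_{\partial B_r}(f\cdot\omega)\omega,\qquad
rJ'=rg'+d(g-J)+d\fint_{\partial B_r}f .
\]
Combining these identities, we find
\[
-rq'(r)=\fint_{\partial B_r}(d\,\omega\otimes\omega-I)f .
\]
By \eqref{first}, $f=(k-1)\theta(x)q(r)+O(\delta^2|q(r)|+\delta|Du-q(r)|)$ with $0\le\theta(x)\le\Delta$. For any unit vector $e$, the positive and the negative part of $d(\omega\cdot e)^2-1$ both have mean $c_d$. So
\begin{equation}\label{ode}
-r\frac{d}{dr}|q|\le(c_d\Delta\delta+N\delta^2)|q|+N\delta\fint_{\partial B_r}|Du-q(r)|.
\end{equation}

Let $X(r)=\av{Du-q(r)}{B_r}$ and $Y(r)=1+\sup_{[r,1]}|q|$. We have $|q-g|\le N\delta\av{Du}{B_r}$ and $\av{Du}{B_r}\le|q|+X$. Compare $u$ in $B_r$ with its harmonic replacement, using \eqref{pert}. For a fixed small $\tau=\tau(d)$ and all small $\delta$, this gives
\[
X(\tau r)\le\tfrac12X(r)+N\delta|q(r)|.
\]
By iteration, $X(r)\le N\delta Y(r)+Nr^{b}$ for some $b=b(d)>0$. The formula for $q'$ shows that $q$ varies by at most $N\delta\av{Du}{B_r}$ on $[r/2,r]$. Consequently
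\[
\int_{r/2}^r\fint_{\partial B_t}|Du-q(t)|\,\frac{dt}t\le N\delta Y(r)+Nr^b .
\]
Integrate \eqref{ode} over dyadic intervals and use that $Y$ is nonincreasing. We obtain
\[
(1-N\delta^2)Y(r)\le N+(c_d\Delta\delta+N\delta^2)\int_r^1Y(t)\,\frac{dt}t .
\]
Gronwall's inequality now yields
\[
\av{Du}{B_r}\le NY(r)\le Nr^{-c_d\Delta\delta-N\delta^2}.
\]
Thus $\beta\le c_d\Delta\delta+N\delta^2$. Dividing the two bounds by $d$ gives (ii). \qed

\end{document}
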